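\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[letterpaper,margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lip}{\operatorname{lip}}
\numberwithin{equation}{section}

\begin{document}

\title{Reifenberg theorems in high and infinite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reifenberg's theorem parametrizes a set that is $\delta$-close to a $k$-plane at all locations and scales. Edelen, Naber and Valtorta showed that the required smallness of $\delta$ does not depend on the ambient dimension. We prove that in a Hilbert space it does not depend on $k$ either, and that the theorem holds for sets of infinite dimension. The parametrization is a homeomorphism of the whole space with the optimal H\"older exponent $1-C\delta^2$, and it is bi-Lipschitz when the flatness numbers are square summable. All constants are absolute, and the set may have holes, as in the theorem of David and Toro.

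For metric spaces, we prove the intrinsic Reifenberg theorem of Cheeger and Colding under the condition $\delta\le c/\log^3(2k)$. In $L^p$ with $p>2$, we show that the constants must depend on $k$. The main tool is a gluing lemma, proved with reversible Markov chains, which takes the place of partitions of unity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Reifenberg's topological disk theorem \cite{R} concerns a closed set in $\R^n$ which, in each ball of radius $r$ centered on it, is within Hausdorff distance $\delta r$ of a $k$-plane. If $\delta$ is small, such a set is locally a bi-H\"older image of a $k$-plane. Snowflake curves show that a Lipschitz parametrization requires a further hypothesis.

The right hypothesis is square summability of the flatness over scales. It appeared in the work of Jones \cite{J} on curves, and Toro \cite{T} used it to get bi-Lipschitz parametrizations in every finite dimension. David and Toro \cite{DT2} extended both theorems to sets with holes, with a parametrization that is a homeomorphism of $\R^n$. Cheeger and Colding \cite[Appendix 1]{CC} proved a version for metric spaces whose balls are Gromov--Hausdorff close to Euclidean balls, which is a basic tool in the study of Ricci limit spaces. See also \cite{DT1,FIKLN,BHS,GV}.

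The dependence on the ambient dimension is now well understood. Schul \cite{Schul} proved Jones' theorem in Hilbert space, and Badger and McCurdy \cite{BM} treated curves in Banach spaces. Edelen, Naber and Valtorta \cite{ENV} proved the theorems of Reifenberg and Toro in Hilbert space, along with Banach space versions, and Hyde \cite{H} did the same for the Hilbert space theorem with holes.

In these results the set has finite dimension $k$, and the constants depend on $k$. This is built into the method, which interpolates between projections by a partition of unity. By the isoperimetric inequality, a partition of unity subordinate to unit balls in $\R^k$ has Lipschitz constant at least $c\sqrt k$ as a map into $\ell^1$. For a set of infinite dimension the construction cannot start.

\medskip

We show that in Hilbert space this dependence can be removed entirely. The proof has two ingredients.

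The first is a linear statement. If a family of affine maps between Hilbert spaces varies by at most $1$ on unit balls, then a single map agrees locally with each of them, up to an error whose size and Lipschitz constant are at most $C$. We prove this by Ball's duality between Lipschitz extension and reversible Markov chains \cite{Ba}.

The glued maps are only Lipschitz, so we have no curvature bounds from which to gain a power. The second ingredient deals with this. We describe each approximating surface as the fixed set of an involution $J$ of the whole space, and follow the quantity $|z-z'|^2+|Jz-Jz'|^2$. Two applications of the gluing lemma let us pass from one scale to the next while changing this quantity only to second order.

\medskip

For metric spaces there is no ambient linear structure, and we do not reach an absolute constant. A second Markov chain argument produces charts that stay accurate over $C\log(2k)$ consecutive scales. We use them to embed the space as a flat subset of Hilbert space, where the first theorem applies. The total loss is a factor $\log^3(2k)$. The published proofs that we know give no explicit dependence on $k$.

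\section{Main theorems}

Throughout, $H$ is a real Hilbert space, and a \emph{plane} is a closed affine subspace of any dimension. The letters $C,c$ denote positive absolute constants. For a closed set $S\subset H$ put
\begin{align}
\theta_S(x,r)&=\inf_P\ \frac1r\max\Big\{\sup_{y\in S\cap B_r(x)}d(y,P),\ \sup_{y\in P\cap B_r(x)}d(y,S)\Big\},\label{eq:theta}\\
\beta^k_S(x,r)&=\inf_{\dim P=k}\ \frac1r\sup_{y\in S\cap B_r(x)}d(y,P).\notag
\end{align}
We call $S$ \emph{$\delta$-flat} if $0\in S$ and, for all $x\in S\cap B_2(0)$ and $0<r\le2$, some plane makes the maximum in \eqref{eq:theta} at most $\delta r$. It is \emph{$(k,\delta)$-flat} if these planes can be taken of finite dimension $k$. A bijection $\Phi$ between metric spaces is \emph{$(A,\gamma)$-bi-H\"older} if both $F=\Phi$ and $F=\Phi^{-1}$ satisfy
\[
d(Fx,Fy)\le A\max\{d(x,y),d(x,y)^\gamma\}.
\]

\begin{theorem}\label{thm:main}
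There is an absolute constant $\delta_0>0$ with the following property. Let $S\subset H$ be $\delta$-flat with $0<\delta\le\delta_0$. Then there are a plane $P_0$ and a homeomorphism $\Phi:H\to H$ such that:
\begin{enumerate}
\item[A)] $\Phi(P_0)\cap B_1(0)=S\cap B_1(0)$, $|\Phi-\id|\le C\delta$, and $\Phi=\id$ outside $B_2(0)$.
\item[B)] $\Phi$ is $(1+C\delta,\,1-C\delta^2)$-bi-H\"older.
\item[C)] $\Phi$ and $\Phi^{-1}$ are Lipschitz with constant $(1+C\delta)e^{CQ^2}$, provided that
\begin{equation}\label{eq:dini}
\int_0^2\theta_S(x,r)^2\,\frac{dr}r\le Q^2\qquad\text{for all }x\in S\cap B_2(0).
\end{equation}
\end{enumerate}
If $S$ is $(k,\delta)$-flat, then $P_0$ can be taken of dimension $k$, and $\theta_S$ may be replaced by $\beta^k_S$ in \eqref{eq:dini}.
\end{theorem}

The dimension and the codimension of $S$ may both be infinite. For finite $k$ we get measure estimates in which the role of $k$ is explicit.

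\begin{corollary}\label{cor:dim}
If $S$ is $(k,\delta)$-flat and $\delta\le\delta_0$, then $S\cap B_1(0)$ has Hausdorff dimension at most $k(1+C\delta^2)$. If \eqref{eq:dini} holds for $\theta_S$ or $\beta_S^k$, then $\mathcal H^k(S\cap B_1(0))\le\omega_k\,e^{Ck(\delta+Q^2)}$, where $\omega_k$ is the volume of the unit ball of $\R^k$.
\end{corollary}

The order $\delta^2$ goes back to Mattila and Vuorinen \cite{MV}, with a constant depending on the ambient dimension. Section \ref{sec:snow} shows that the dimension bound and the exponent in B) are sharp for every $k$, up to the value of $C$.

\subsection{Sets with holes}
Theorem \ref{thm:main} follows from a statement about families of planes, modeled on \cite[Theorems 2.15 and 2.23]{DT2}. Let $R_P$ be the orthogonal reflection across a plane $P$, and $U_P$ its linear part. We compare planes in $B_r(x)$ by
\[
d_{x,r}(P,P')=r^{-1}|R_Px-R_{P'}x|+\|U_P-U_{P'}\|.
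\]
Fix $0<r_0\le1$ and put $r_j=100^{-j}r_0$. Let $P_0$ be a plane, and set $E_0=P_0$ and $P_{0,x}=P_0$. Suppose that for each $j\ge1$ we are given a set $E_j\subset H$ and planes $P_{j,x}$, $x\in E_j$. With $\sup\emptyset=0$, define
\[
e_j(w)=\sup\big\{d_{x,r_j}(P_{j,x},P_{i,y}):\ i\in\{j-1,j\},\ x\in E_j,\ y\in E_i,\ x,y\in B_{3r_{j-1}}(w)\big\}.
\]

\begin{theorem}\label{thm:holes}
There is an absolute constant $\delta_1>0$ with the following property. Let $0<\delta\le\delta_1$. Suppose that for all $j\ge1$ we have $e_j\le\delta$, and that each $x\in E_j$ satisfies $d(x,P_{j,x})\le\delta r_j$ and is within distance $r_{j-1}$ of a point of $E_{j-1}$. Then there is a homeomorphism $\Phi:H\to H$ such that, with $\Sigma=\Phi(P_0)$:
\begin{enumerate}
\item[A)] $|\Phi-\id|\le C\delta r_0$, and $\Phi(z)=z$ if $d(z,E_1)\ge5r_1$. For $x\in E_j$, each of the sets $\Sigma$ and $P_{j,x}$ lies within $C\delta r_j$ of the other in $B_{2r_j}(x)$. In particular $\bigcap_{j\ge1}E_j\subset\Sigma$.
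\item[B)] $\Phi$ is $(1+C\delta,\,1-C\delta^2)$-bi-H\"older.
\item[C)] If $\sum_{j\ge1}e_j(w)^2\le Q^2$ for all $w\in H$, then $\Phi$ and $\Phi^{-1}$ are Lipschitz with constant $(1+C\delta)e^{CQ^2}$.
\end{enumerate}
\end{theorem}

\subsection{Metric and Banach spaces}
Let $X$ be a metric space. A \emph{$\delta$-chart} on $B_r(x)\subset X$ is a map $\phi:B_r(x)\to\R^k$, not necessarily continuous, which changes distances by at most $\delta r$ and whose image comes within $\delta r$ of every point of $B_r(\phi(x))$. Up to an absolute factor in $\delta$, such a chart exists exactly when $B_r(x)$ is within Gromov--Hausdorff distance $\delta r$ of a Euclidean $k$-ball of radius $r$.

\begin{theorem}\label{thm:metric}
For each $\gamma\in(0,1)$ there is $c(\gamma)>0$, independent of $k$, with the following property. Let $X$ be a complete metric space and $p\in X$. Suppose that every ball $B_r(x)$ with $x\in B_{10^5}(p)$ and $r\le10^5$ has a $\delta$-chart into $\R^k$, where
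\[
0<\delta\le\frac{c(\gamma)}{\log^3(2k)}.
\]
Then there is a $(2,\gamma)$-bi-H\"older map from $B_{1/2}(p)$ onto an open subset of $\R^k$.
\end{theorem}

The Banach space theorem of \cite{ENV} for flat sets cannot be made independent of $k$, even in spaces with the same smoothness power as Hilbert space.

\begin{prop}\label{prop:Lp}
Let $2<p<\infty$, $\sqrt{2/p}<\gamma\le1$, $\delta>0$ and $A\ge1$. For some $k$ there is a closed set $S\subset L^p[0,1]$, containing $0$, with the following two properties. In each ball $B_r(x)$ centered on $S$, some $k$-plane makes the maximum in \eqref{eq:theta} at most $\delta r^2$. There is no $(A,\gamma)$-bi-H\"older map $\phi$ from a normed space $V$ onto a subset of $L^p$ with $\phi(V)\cap B_1(0)=S\cap B_1(0)$.
\end{prop}

\begin{remark}
We do not know whether the logarithm in Theorem \ref{thm:metric} is needed, or what happens in $L^p$ for $p<2$.
\end{remark}

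\section{Preliminaries}

In this section $K$ denotes a second Hilbert space. For a map $u$ defined near $z$ we write
\[
\lip u(z)=\limsup_{y\to z}\frac{|u(y)-u(z)|}{|y-z|},\qquad [u]_{z,r}=r^{-1}|u(z)|+\lip u(z),\qquad [u]_z=[u]_{z,1}.
\]
Thus $d_{x,r}(P,P')=[R_P-R_{P'}]_{x,r}$. We have $[\varphi u]_z\le[\varphi]_z[u]_z$ for scalar $\varphi$, and $[A]_y\le(1+|y-z|)[A]_z$ for affine $A$. If $\lip u\le L$ at every point of an open convex set, then $u$ is $L$-Lipschitz there.

We will use one explicit map. Let $\xi$ be a standard Gaussian vector in $\R^k$, and let $W(u)=e^{i\langle u,\xi\rangle}$, viewed in complex $L^2$ with its real inner product. Then $W$ is $1$-Lipschitz, each $DW(u)$ is a linear isometry, and
\begin{equation}\label{eq:W}
|W(u)|=1,\qquad |W(u+v)-W(u)-DW(u)v|\le|v|^2.
\end{equation}

\subsection{Tilting control}

\begin{lemma}\label{lem:tilt}
Let $x\in S$ and $\eps\le1/20$. Suppose that $S\cap B_r(x)$ lies within $\eps r$ of each of the planes $P,P'$, and that $d(y,S)<r/10$ for $y\in P\cap B_r(x)$. Suppose that either the same is true for $y\in P'\cap B_r(x)$, or $\dim P=\dim P'<\infty$. Then $d_{x,r}(P,P')\le C\eps$.
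\end{lemma}

\begin{proof}
Take $r=1$. Clearly $|R_Px-R_{P'}x|\le4\eps$. Let $\pi,\pi'$ be the orthogonal projections onto the linear parts $V,V'$, and put $t=\|\pi'^\perp\pi\|$.

Given $v\in V$ with $|v|=1/2$, let $y\in P$ be the point with $\pi(y-x)=v$, and choose $s\in S$ with $|s-y|<1/10$. Both $\pi^\perp(s-x)$ and $\pi'^\perp(s-x)$ have norm at most $2\eps$. Since $v=\pi(s-x)-\pi(s-y)$, we get $|\pi'^\perp v|\le4\eps+t/10$. Hence $t\le10\eps$.

In the first case $\|\pi^\perp\pi'\|\le10\eps$ by symmetry. In the second case the same bound holds because $\pi':V\to V'$ and its adjoint $\pi:V'\to V$ have the same singular values. Finally $\pi-\pi'=\pi'^\perp\pi-\pi'\pi^\perp$.
\end{proof}

\subsection{Markov chains}
A \emph{chain} is a stationary reversible Markov chain $Z_0,Z_1,\dots$ on a finite set $Y$, with transition probabilities $p(x,y)$. A \emph{form} is a map $\omega:Y\times Y\to K$ with $\omega(y,x)=-\omega(x,y)$. The next two lemmas adapt Ball's proof of his extension theorem \cite{Ba} to forms. The martingale in the second is used in the same way by Mendel and Naor \cite{MN}.

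\begin{lemma}\label{lem:dual}
Let $\psi_1,\dots,\psi_N$ be nonnegative convex functions on a vector space, and let $M>0$. Suppose that for all positive weights $\lambda_i$ there is $g$ with $\sum\lambda_i\psi_i(g)\le M\sum\lambda_i$. Then there is $g$ with $\max_i\psi_i(g)\le2M$.
\end{lemma}

\begin{proof}
Otherwise the convex set of $s\in\R^N$ that dominate $(\psi_i(g))_i$ for some $g$ is disjoint from $(-\infty,2M)^N$. Separation gives a probability vector $\lambda$ with $\sum\lambda_i\psi_i(g)\ge2M$ for all $g$. Increasing each $\lambda_i$ slightly contradicts the hypothesis.
\end{proof}

\begin{lemma}\label{lem:potential}
Consider a chain with $p(x,x)\ge1/2$, a form $\omega$, and a map $f:Y\to K$. Put
\[
\cE_t=f(Z_t)-f(Z_0)-\sum_{s=1}^t\omega(Z_{s-1},Z_s).
\]
For each $n\ge1$ there are $t<n$ and $g:Y\to K$ with
\[
\E|g(Z_0)-f(Z_0)|^2\le\E|\cE_t|^2,\qquad \E|g(Z_1)-g(Z_0)-\omega(Z_0,Z_1)|^2\le\tfrac2n\E|\cE_n|^2.
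\]
\end{lemma}

\begin{proof}
Let $g_t(x)=f(x)+\E[\cE_t\mid Z_0=x]$. Each $g_t$ satisfies the first inequality, by Jensen. By the Markov property,
\[
\E[\cE_n\mid Z_0,\dots,Z_s]=g_{n-s}(Z_s)-f(Z_0)-\sum_{l\le s}\omega(Z_{l-1},Z_l).
\]
For some $1\le s\le n$, the $s$-th increment of this martingale has second moment at most $\E|\cE_n|^2/n$. Put $g=g_{n-s}$. Given the past with $Z_{s-1}=x$, the conditional second moment of that increment is the variance of $h(y)=g(y)-\omega(x,y)$ under $p(x,\cdot)$. This variance equals
\[
\tfrac12\sum_{y,y'}p(x,y)p(x,y')|h(y)-h(y')|^2\ \ge\ p(x,x)\sum_yp(x,y)|h(y)-h(x)|^2.
\]
Since $h(x)=g(x)$, averaging over $x$ finishes the proof.
\end{proof}

We also need the forward--backward decomposition of Lyons and Zheng \cite{LZ}, which was brought to Lipschitz extension in \cite{NPSS}. Let $F$ be a $K$-valued function of a path segment of length $h$ that changes sign when the segment is reversed. Let $F_t$ be its value on $(Z_{(t-1)h},\dots,Z_{th})$, and put
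\[
b(x)=\E[F_1\mid Z_0=x],\qquad D_t=F_t-b(Z_{(t-1)h}),\qquad D_t^*=-F_t-b(Z_{th}).
\]
The $D_t$ are martingale differences. The $D_t^*$ are the same differences for the reversed chain, which has the same law. Directly from the definitions,
\begin{equation}\label{eq:fb}
2F_t=D_t-D_t^*+b(Z_{(t-1)h})-b(Z_{th}).
\end{equation}
Summing and using orthogonality gives
\begin{equation}\label{eq:sqrt}
\Big\|\sum_{t=1}^NF_t\Big\|_{L^2}\le2\sqrt N\,\|F_1\|_{L^2}.
\end{equation}
When $h=1$ and $F$ is a form $\omega$, we write $b_\omega$, $D_t[\omega]$ and $D_t^*[\omega]$. These are linear in $\omega$.

\section{Dimension dependence: examples}

\subsection{A snowflake in every dimension}\label{sec:snow}
We use Schoenberg's embedding \cite{Sch}. For small $\kappa>0$, send $u\in\R^k$ to the function
\[
f(u):\ \rho\mapsto\sqrt\kappa\,\rho^{1-\kappa}\big(W(u/\rho)-1\big),
\]
viewed in $L^2((0,\infty),d\rho/\rho)$. By scaling, $|f(u)-f(u')|=c_\kappa|u-u'|^{1-\kappa}$.

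Given $u$ and $s>0$, let $Lv$ be the function equal to $\sqrt\kappa\rho^{-\kappa}DW(u/\rho)v$ for $\rho>s$ and to $0$ otherwise. Then $|Lv|=s^{-\kappa}|v|/\sqrt2$. For $|v|\le s$, \eqref{eq:W} gives
\[
|f(u+v)-f(u)-Lv|^2\le\kappa\int_0^s4\rho^{2-2\kappa}\frac{d\rho}\rho+\kappa\int_s^\infty\rho^{2-2\kappa}\frac{s^4}{\rho^4}\frac{d\rho}\rho\le C\kappa s^{2-2\kappa}.
\]
So $f(\R^k)$ is $(k,C\sqrt\kappa)$-flat, and each of its balls has dimension $k/(1-\kappa)$. This is the sharpness claimed after Corollary \ref{cor:dim}.

\subsection{Failure in $L^p$}
The example is a quadric. It is built from a standard deformation between a space and the sum of a subspace and the corresponding quotient; compare \cite{KO}.

\begin{proof}[Proof of Proposition \ref{prop:Lp}]
By Kashin's theorem \cite{Kas}, $\ell_2^n$ embeds in $\ell_{p'}^{2n}$ with distortion at most $C$, where $p'=p/(p-1)$. The adjoint is a map $q:\ell_p^{2n}\to\ell_2^n$ with $\|q\|\le C$, under which every $z$ has a preimage of norm at most $|z|$. The space $\R\oplus_p\ell_p^{2n}\oplus_p\ell_2^n$ is isometric to a subspace of $L^p$. In it, let
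\[
S=\{(t,y,z):qy=\delta tz\}.
\]
Fix $x=(t,y,z)\in S$. Then $x+(s,\eta,\zeta)\in S$ exactly when $q\eta=\delta(t\zeta+sz+s\zeta)$. Dropping the term $s\zeta$ defines a plane of dimension $k=2n+1$. One passes between the two equations by changing $\eta$ by at most $\delta|s||\zeta|$, which proves the first property.

Suppose that $\phi$ exists. Below, $C'$ and $c'$ may depend on $p,\gamma,\delta,A$, but not on $n$. Let $x_0=(\frac12,0,0)$. On $S\cap B_{1/4}(x_0)$ we have $z=qy/(\delta t)$, so the projection $\Pi(t,y,z)=(t,y)\in\ell_p^{2n+1}$ is $C'$-bi-Lipschitz there. The set $S$ also contains $\{0\}\times\{0\}\times\ell_2^n$. For a small $\rho>0$ independent of $n$ and for $|z|=1$, the point
\[
\phi\big(\phi^{-1}(0,0,\rho z)-\phi^{-1}(0)+\phi^{-1}(x_0)\big)
\]
lies in $S\cap B_{1/4}(x_0)$. Let $F(z)$ be its image under $\Pi$. Then
\[
\|F(z)-F(z')\|\le C'|z-z'|^{\gamma^2},\qquad\|F(z)-F(-z)\|\ge c'.
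\]
Each coordinate of $F(z)-F(-z)$ is odd, so it has median zero on the sphere. By L\'evy's concentration inequality \cite{MS}, the distance to a set of measure at least $1/2$ has $a$-th moment at most $C(a)n^{-a/2}$. So each coordinate has $p$-th moment at most $C'n^{-p\gamma^2/2}$. Summing gives $c'\le C'n^{1-p\gamma^2/2}$, which is false for large $n$.
\end{proof}

\section{Gluing Lemma}

Here we state the Gluing Lemma and deduce Theorem \ref{thm:holes} from it. The lemma is proved in Section \ref{sec:gluing-proof}.

\subsection{Intuition for the Gluing Lemma}
Given affine maps $A_x$ that vary slowly with $x$, one would normally form $\sum_x\varphi_xA_x$ with a partition of unity. The conditions that we want this map to satisfy are convex. By duality it is therefore enough to satisfy them on average, with respect to one set of weights at a time. The weights define a Markov chain, and we use that chain to average.

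The resulting error is a line integral along the chain, similar to L\'evy's stochastic area. Reversibility bounds it in $L^2$ with no reference to dimension, much as in the work of Lyons and Stoica \cite{LS} on diffusions.

\subsection{Gluing lemma}

\begin{lemma}[Gluing]\label{lem:glue}
Let $H,K$ be Hilbert spaces and let $E\subset H$ be any set. For $x\in E$, let $A_x:H\to K$ be a continuous affine map with linear part $L_x$. Suppose that $[A_x-A_y]_x\le1$ whenever $|x-y|\le1$. Then there is $g:E\to K$ such that, for all $x,y\in E$ with $|x-y|\le1/2$,
\[
|g(x)-A_x(x)|\le C,\qquad|g(y)-g(x)-L_x(y-x)|\le C|y-x|.
\]
\end{lemma}

We use it in the following local form.

\begin{lemma}\label{lem:local}
Let $\Omega\subset H$ be open, and let $a$ be a function on $\Omega$ bounded above and below by positive constants. Put $a^*(z)=\sup_{\Omega\cap B_2(z)}a$. In the hypotheses below, $y,z\in\Omega$ and $|y-z|\le1$.
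\begin{enumerate}
\item[A)] If $A_z:H\to K$ are affine and $[A_z-A_y]_z\le a(z)$, then there is $g:\Omega\to K$ with $[g-A_z]_z\le Ca^*(z)$ for all $z$.
\item[B)] If $L_z:K\to K$ are linear, $\|L_z-L_y\|\le a(z)$, and $u:\Omega\to K$ satisfies $[u]_z\le a(z)$, then there is $g:\Omega\to K$ with $[g-L_zu]_z\le Ca^*(z)^2$ for all $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(F_z,q)=(A_z,1)$ in case A), and $(F_z,q)=(L_zu,2)$ in case B). We first find $g^t$ on $\Omega^t=\{a\le t\}$ with $[g^t-F_z]_z\le Ct^q$ at interior points. In case A), apply Lemma \ref{lem:glue} to the maps $A_z/t$. In case B), apply it on the set $\{(z,u(z)/t):z\in\Omega^t\}\subset H\oplus K$ to the linear maps $(h,v)\mapsto L_zv/(2t)$. If $\tilde g$ is the result, put $g^t(z)=2t^2\tilde g(z,u(z)/t)$.

Now let $t_i=2^{-i}\sup a$, and define
\[
\varphi_i(z)=\min\big\{1,\big(d(z,\Omega\setminus\Omega^{t_i})-\tfrac12\big)_+\big\}.
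\]
These functions are $1$-Lipschitz and decrease in $i$. On $\Omega$ we have $\varphi_0=1$, and $\varphi_i=0$ for large $i$. Put $g=\sum_i(\varphi_i-\varphi_{i+1})g^{t_i}$. If $t_{i+1}\ge a^*(z)$, then $\varphi_i=\varphi_{i+1}=1$ near $z$. Hence
\[
[g-F_z]_z\le\sum_{t_i<2a^*(z)}Ct_i^q\le Ca^*(z)^q.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:holes} given Lemma \ref{lem:glue}}

Write $R_{j,x}$ for the reflection across $P_{j,x}$. Put $e_0=\delta$ and $\eps_j(w)=\max_{0\le i\le j}2^{i-j}e_i(w)$. Then
\begin{equation}\label{eq:eps}
2^{-j}\delta\le\eps_j\le\delta,\qquad e_j\le\eps_j,\qquad\eps_{j-1}\le2\eps_j,\qquad\sum_{j\ge1}\eps_j^2\le2\delta^2+2\sum_{j\ge1}e_j^2.
\end{equation}

\subsubsection{Inductive claim}
We construct homeomorphisms $\sigma_j$ of $H$ for $j\ge1$, and put
\[
\Phi_j=\sigma_j\circ\dots\circ\sigma_1,\qquad J_j=\Phi_j\circ R_{P_0}\circ\Phi_j^{-1},\qquad\varrho_j(z,z')^2=|z-z'|^2+|J_jz-J_jz'|^2,
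\]
with $\Phi_0=\id$. Thus $J_j$ is an involution with fixed set $\Phi_j(P_0)$. We claim that the following hold for an absolute constant $\Lambda\ge1$.
\begin{enumerate}
\item \emph{Flatness.} If $x\in E_j$, $|z-x|<3r_j$ and $|z-w|\le r_j$, then $[J_j-R_{j,x}]_{z,r_j}\le\Lambda\eps_j(w)$.
\item \emph{Small movement.} We have $[\sigma_j-\id]_{z,r_j}\le C\Lambda\delta$ for all $z$, and $\sigma_j(z)=z$ if $d(z,E_j)\ge5r_j$.
\item \emph{Comparison.} If $d(z,E_j)<6r_j$, then for all $z'$ close enough to $z$,
\[
\varrho_{j-1}(z,z')=\sqrt2\,(1+O(\Lambda\delta))\,|z-z'|.
\]
\item \emph{Power gain.} If $d(z,E_j)<3r_j$ and $|z-w|\le r_j$, then for all $z'$ close enough to $z$,
\[
\varrho_j(\sigma_jz,\sigma_jz')=\big(1+O(\Lambda^2\eps_j(w)^2)\big)\,\varrho_{j-1}(z,z').
\]
\end{enumerate}
Item 1 is trivial for $j=0$. We assume it for $j-1$ and prove all four items for $j$. Until $\Lambda$ is chosen, constants are independent of $\Lambda$, and $\delta$ is so small that $C\Lambda^2\delta\le1/100$.

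\subsubsection{Construction}
Rescale so that $r_j=1$ and $r_{j-1}=100$. Write $J=J_{j-1}$, and let $\Omega=\{z:d(z,E_j)<8\}$. For $z\in\Omega$ choose $x(z)\in E_j$ with $|z-x(z)|<8$. Put $R_z=R_{j,x(z)}$, and let $U_z$ be its linear part.

The maps below are defined once and for all. To estimate them we fix an arbitrary $w\in H$ and $x\in E_j\cap B_{200}(w)$, and we write
\[
\eps=\eps_j(w),\qquad\eta=\Lambda\eps,\qquad R=R_{j,x},\qquad U=DR.
\]
For $z\in\Omega\cap B_{100}(w)$ we have
\begin{equation}\label{eq:input}
[R_z-R]_z\le C\eps,\qquad[J-R]_z\le C\eta.
\end{equation}
Indeed, choose $x'\in E_{j-1}$ within $100$ of $x(z)$. The points $x$, $x(z)$ and $x'$ lie in $B_{300}(w)$, so $[R_z-R]_z$ and $[R_{j-1,x'}-R]_z$ are at most $Ce_j(w)$. Item 1 for $j-1$ gives $[J-R_{j-1,x'}]_z\le100\Lambda\eps_{j-1}(w)$, and we use \eqref{eq:eps}.

Apply Lemma \ref{lem:local} A) to the maps $R_z$, with
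\[
a(z)=2^{-j}\delta+\sup\{[R_z-R_y]_z:y\in\Omega,\ |y-z|\le1\},
\]
and call the result $G$. By \eqref{eq:input}, $a\le C\eps$ on $\Omega\cap B_{99}(w)$. Put $u=\frac12(G-J)$. Apply Lemma \ref{lem:local} B) to $U_z$ and $u$, with the function $a(z)+[u]_z$, and call the result $g$. Define the errors $\ell=G-R$ and $h=g-Uu$. At every point of $\Omega\cap B_{95}(w)$,
\begin{equation}\label{eq:errors}
[\ell]\le C\eps,\qquad[u]\le C\eta,\qquad[h]\le C\eta^2.
\end{equation}
The point is that the first bound does not involve $\Lambda$.

Suppose that $|z-x|<6$ and $|z-w|\le2$. Since $|Rx-x|\le2\delta$, \eqref{eq:input} gives
\begin{equation}\label{eq:Jz}
|Jz-x|<|z-x|+\tfrac12,\qquad\lip J(z)\le2.
\end{equation}
So \eqref{eq:errors} applies at $Jz$ as well as at $z$. We may therefore define, on $\{d(\cdot,E_j)<6\}$,
\[
v=\tfrac12(u\circ J-g),
\]
and $[v]_z\le C\eta$. Finally put
\[
\sigma_j=\id+\varphi v,\qquad\varphi=\min\{1,(5-d(\cdot,E_j))_+\}.
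\]
Taking $w=z$ in the estimates gives items 2 and 3. In particular $\sigma_j-\id$ is $\frac12$-Lipschitz, so $\sigma_j$ is a bi-Lipschitz homeomorphism of $H$.

\subsubsection{Item 1: flatness}
Let $|z-x|<7/2$ and $|z-w|\le2$. By \eqref{eq:Jz}, $\varphi=1$ near $z$ and near $Jz$. We write compositions as products. Since $J^2=U^2=\id$ and $2v=uJ-Uu-h$, near $z$ we have
\begin{align}
v+UvJ&=-\tfrac12(h+UhJ),\label{eq:tangent}\\
vJ-Uv&=u-UuJ+\tfrac12(Uh-hJ).\notag
\end{align}
Next, $2u=R-J+\ell$ and $U(RJ-\id)=J-R$, so $2UuJ=J-R+U\ell J$. Substituting, the terms in $J-R$ cancel:
\[
\sigma_jJ-R\sigma_j=J-R+vJ-Uv=\tfrac12(\ell-U\ell J+Uh-hJ).
\]
The left side equals $(J_j-R)\circ\sigma_j$. If $|y-x|<3$ and $|y-w|\le1$, we may take $z=\sigma_j^{-1}(y)$. Then \eqref{eq:errors} gives
\[
[J_j-R]_y\le C_1\eps+C_1\Lambda^2\eps^2.
\]
Choose $\Lambda=2C_1$. Since $\Lambda^2\eps\le1$, item 1 follows.

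\subsubsection{Item 4: power gain}
Take $|z-x|<3$, $|z-w|\le1$, and $z'$ close to $z$. Put
\[
\alpha=z'-z,\quad\alpha^*=Jz'-Jz,\quad\nu=v(z')-v(z),\quad\nu^*=v(Jz')-v(Jz).
\]
Then $|\nu|$, $|\nu^*|$ and $|\alpha^*-U\alpha|$ are at most $C\eta|\alpha|$. By \eqref{eq:tangent}, $|\nu+U\nu^*|\le C\eta^2|\alpha|$. As $J_j\sigma_j=\sigma_jJ$ and $U$ is self-adjoint,
\begin{align*}
\varrho_j(\sigma_jz,\sigma_jz')^2-\varrho_{j-1}(z,z')^2
&=|\alpha+\nu|^2+|\alpha^*+\nu^*|^2-|\alpha|^2-|\alpha^*|^2\\
&=2\langle\alpha,\nu+U\nu^*\rangle+2\langle\alpha^*-U\alpha,\nu^*\rangle+|\nu|^2+|\nu^*|^2.
\end{align*}
This is $O(\eta^2|\alpha|^2)$, and the induction is complete.

\subsubsection{Distortion estimates}
From now on $\Lambda$ is absorbed in $C$. By item 2, the $\Phi_j$ converge uniformly to a map $\Phi$, and $|\Phi-\Phi_j|\le C\delta r_j$. We claim that $\Phi_n$ and $\Phi_n^{-1}$ are Lipschitz with constant
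\begin{equation}\label{eq:Kn}
K_n=(1+C\delta)\exp\Big(C\sup_w\sum_{j=1}^n\eps_j(w)^2\Big).
\end{equation}
Fix $z_0$, and put $z_j=\Phi_j(z_0)$ and $w=\Phi(z_0)$. Then $|z_{j-1}-w|\le r_j/50$. Let $m\in\{1,\dots,n\}$ be the largest index with $d(z_{m-1},E_m)<6r_m$. If there is none, then $\Phi_n=\id$ near $z_0$. For $m<j\le n$ we have $\sigma_j=\id$ near $z_{j-1}$. For $1\le j<m$,
\[
d(z_{j-1},E_j)\le r_j/25+6r_m+(r_{m-1}+\dots+r_j)<3r_j.
\]
So we can apply item 4 for each $j<m$, starting from $\varrho_0(z_0,z')=\sqrt2|z_0-z'|$, and then items 3 and 2 for $j=m$. This shows that $|\Phi_nz_0-\Phi_nz'|/|z_0-z'|$ lies in $[K_n^{-1},K_n]$ for $z'$ near $z_0$. Since $\Phi_n$ is a homeomorphism, $\lip\Phi_n$ and $\lip\Phi_n^{-1}$ are at most $K_n$ everywhere. The claim follows.

By \eqref{eq:eps}, $K_n\le(1+C\delta)r_n^{-\tau}$ with $\tau=C\delta^2$. Also $|\Phi_j^{-1}-\Phi_{j-1}^{-1}|\le CK_{j-1}\delta r_j$. So $\Phi_n^{-1}$ converges uniformly, its limit is $\Phi^{-1}$, and $|\Phi^{-1}-\Phi_n^{-1}|\le C\delta r_n^{1-\tau}$. If $r_{n+1}<|x-y|\le r_n$ and $F=\Phi^{\pm1}$, then
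\[
|Fx-Fy|\le K_n|x-y|+C\delta r_n^{1-\tau}\le(1+C\delta)|x-y|^{1-\tau}.
\]
If $|x-y|>r_0$, we use $|F-\id|\le C\delta r_0$ instead. This proves B). Part C) follows from \eqref{eq:eps} and \eqref{eq:Kn}.

\subsubsection{Finishing the proof}
It remains to prove A). If $d(z,E_1)\ge5r_1$, then $d(z,E_j)\ge5r_j$ for all $j\geq1$, so $\Phi(z)=z$.

Let $x\in E_j$, $P=P_{j,x}$ and $f=J_j-R_P$. On $B_{3r_j}(x)$, item 1 shows that $|f|\le\Lambda\delta r_j$ and that $f$ is $\Lambda\delta$-Lipschitz. Each point of $\Sigma\cap B_{2r_j}(x)$ is within $C\delta r_j$ of a fixed point $z$ of $J_j$, and $2d(z,P)=|f(z)|\le\Lambda\delta r_j$. This gives one inclusion.

For the other, let $y\in P\cap B_{2r_j}(x)$, and let $\pi$ project onto the linear part $V$ of $P$. The map $\nu\mapsto\frac12\pi^\perp f(y+\nu)$ is a contraction of the closed ball of radius $\Lambda\delta r_j$ in $V^\perp$. Let $\nu$ be its fixed point, and put $z=y+\nu$ and $\zeta=J_jz-z$. Then $\zeta=f(z)-2\nu=\pi f(z)$ lies in $V$. As $J_j(z+\zeta)=z$, we get $f(z+\zeta)-f(z)=-2\zeta$, which forces $\zeta=0$. So $z\in\Phi_j(P_0)$, and $d(y,\Sigma)\le C\delta r_j$. The last assertion of A) follows because $\Sigma$ is closed. \qed

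\section{Proof of Gluing Lemma \ref{lem:glue}}\label{sec:gluing-proof}

\subsection{Construction}
Put $f(x)=A_x(x)$, and define the forms
\[
\xi(x,y)=y-x,\qquad\omega(x,y)=\tfrac12(L_x+L_y)(y-x).
\]
It suffices to find $g$ for which all the convex quantities
\[
\psi_x(g)=|g(x)-f(x)|^2,\qquad\psi_{xy}(g)=\frac{|g(y)-g(x)-\omega(x,y)|^2}{|x-y|^2}\quad(0<|x-y|\le\tfrac12)
\]
are at most $C$. These conditions define weakly closed subsets of a product of closed balls of $K$. By weak compactness we may assume that $E$ is finite.

By Lemma \ref{lem:dual}, we may fix positive weights $\lambda_x$ and $\lambda_{xy}=\lambda_{yx}$ for these quantities, and bound only the weighted average. Set $\lambda_{xy}=0$ for all other pairs. Normalize so that $\mu(x)=\lambda_x+\sum_y\lambda_{xy}$ is a probability measure. Define
\[
p(x,y)=\frac{\lambda_{xy}}{72\,n\,\mu(x)|x-y|^2}\qquad(y\ne x),
\]
with $n$ so large that the remaining mass $p(x,x)$ is at least $1/2$. This is a chain with stationary measure $\mu$. Its steps have length at most $1/2$, and
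\begin{equation}\label{eq:speed}
\sum_yp(x,y)|y-x|^2\le\frac1{72n}.
\end{equation}
With $\cE_t$ as in Lemma \ref{lem:potential}, we will prove that
\begin{equation}\label{eq:goal}
\E|\cE_t|^2\le C\qquad\text{for }t\le n.
\end{equation}
Given this, Lemma \ref{lem:potential} yields $g$ with $\sum_x\mu(x)\psi_x(g)\le C$ and $\frac1{72n}\sum_{x,y}\lambda_{xy}\psi_{xy}(g)\le C/n$, as required. We prove \eqref{eq:goal} for $t=n$. The proof for a shorter path is the same.

\subsection{Crossing estimate}
Let $M_t=\sum_{s\le t}D_s[\xi]$ and $M_t^*=\sum_{s\le t}D^*_s[\xi]$. By \eqref{eq:speed}, $|b_\xi|\le1/6$, so \eqref{eq:fb} gives
\begin{equation}\label{eq:incr}
2|Z_t-Z_s|\le|M_t-M_s|+|M_t^*-M_s^*|+\tfrac13.
\end{equation}
Starting at time $0$, mark each successive time at which $M$ has moved by at least $1/6$ from its value at the previous mark. Let $\nu$ be the number of marks in $(0,n]$. By \eqref{eq:speed} and optional stopping, the conditional probability of one more mark is at most $36/72$. Hence $\mathbb P(\nu\ge i)\le2^{-i}$.

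Let $\nu^*$ be the same count for the reversed chain, and put $T=\nu+\nu^*+3$. Then $\E T^4\le C$. The increments of $M^*$ have length at most $1$, so $|M_n^*|\le2T$.

In the same way, mark each successive time at which $Z$ has moved by more than $1/2$ from its value at the previous mark. Let $N$ be the number of these marks. By \eqref{eq:incr}, between two consecutive ones either $M$ or $M^*$ moves by more than $1/3$, and so receives a mark of its own. Thus $N\le\nu+\nu^*$.

Each $Z_t$ is within distance $1$ of the position at the preceding mark. Applying the hypothesis on the $A_x$ along the marked positions, we obtain for $s,t\le n$
\begin{equation}\label{eq:osc}
\|L_{Z_s}-L_{Z_t}\|\le T-1,\qquad|f(Z_n)-A_{Z_0}(Z_n)|\le T^2.
\end{equation}

\subsection{The line integral}
For an operator $L$ put $\omega_L=\omega-L\xi$. Take $L=L_{Z_0}$ and $L'=L_{Z_n}$. Then
\[
\cE_n=f(Z_n)-A_{Z_0}(Z_n)-\sum_{t=1}^n\omega_L(Z_{t-1},Z_t),
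\]
and the first difference is controlled by \eqref{eq:osc}.

For the sum we use \eqref{eq:fb}. The operator $L$ is known at time $0$, so the $D_t[\omega_L]$ are martingale differences. The $D^*_t[\omega_L]$ are not, since the reversed chain does not know $L$. But it knows $L'$, and by linearity $D_t^*[\omega_L]=D_t^*[\omega_{L'}]+(L'-L)D_t^*[\xi]$. Therefore
\[
2\sum_{t=1}^n\omega_L(Z_{t-1},Z_t)=\sum_{t=1}^nD_t[\omega_L]-\sum_{t=1}^nD_t^*[\omega_{L'}]-(L'-L)M_n^*+b_{\omega_L}(Z_0)-b_{\omega_L}(Z_n).
\]
By \eqref{eq:speed} and \eqref{eq:osc}, for each $t\le n$,
\[
\sum_yp(Z_t,y)|\omega_L(Z_t,y)|^2\le T^2/n.
\]
So the first sum on the right has second moment at most $\E T^2$. By reversibility the same holds for the second sum. The third term is at most $2T^2$, and the last two are at most $T$ each. Since $\E T^4\le C$, this proves \eqref{eq:goal} and the lemma. \qed

\section{Reifenberg-flat sets}

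\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $b$ denote $\theta_S$, or $\beta_S^k$ if we are proving that variant. In both cases
\begin{equation}\label{eq:mono}
r\,b(x,r)\le r'\,b(x',r')\qquad\text{when }B_r(x)\subset B_{r'}(x').
\end{equation}
Take $r_0=1/100$ and $t_j=10r_{j-1}$, and let $E_j=E=S\cap B_{3/2}(0)$ for $j\ge1$. Let $P_0$ be the plane given by flatness in $B_2(0)$. For $x\in E$, let $P_{j,x}$ be a plane that achieves $b(x,t_j)$ up to $2^{-j}\delta$.

Every point of $P_{j,x}\cap B_{0.9t_j}(x)$ is within $C\delta t_j$ of $S$. For $b=\theta_S$ this is clear. For $b=\beta_S^k$ it follows by comparing $P_{j,x}$ with the $k$-plane given by flatness, using the second case of Lemma \ref{lem:tilt}.

If $x,y,i$ are as in the definition of $e_j(w)$ and $i\ge1$, then $B_{r_j}(x)\subset B_{0.9t_i}(y)$. So the first case of Lemma \ref{lem:tilt} gives
\begin{equation}\label{eq:ej}
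d_{x,r_j}(P_{j,x},P_{i,y})\le C\big(b(x,t_j)+b(y,t_i)+2^{-j}\delta\big)\le C\delta.
\end{equation}
It also gives $d_{x,r_1}(P_{1,x},P_0)\le C\delta$. Thus Theorem \ref{thm:holes} applies with $C\delta$ in place of $\delta$. This gives B), the last two assertions of A), and $E\subset\Sigma$.

Conversely, let $z\in\Sigma\cap B_1(0)$. Then $d(z,P_0)\le C\delta$, so $d(z,S)<r_1$. If $d(z,S)<r_j$, choose $x\in E$ with $|z-x|<r_j$. Then $d(z,P_{j,x})\le C\delta r_j$, and hence $d(z,S)\le C\delta r_j<r_{j+1}$. By induction $z\in S$.

For C), fix $w$ and choose $x_w\in\overline E$ with $|x_w-w|\le2d(w,E)$. If $j\ge2$ and $e_j(w)\neq0$, both balls in \eqref{eq:ej} lie in $B_{2t_{j-1}}(x_w)$. By \eqref{eq:mono},
\[
e_j(w)^2\le C\int_{2t_{j-1}}^{4t_{j-1}}b(x_w,r)^2\,\frac{dr}r+C4^{-j}\delta^2.
\]
These intervals are disjoint, so $\sum_je_j(w)^2\le C(Q^2+\delta^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
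The set $S\cap B_1(0)$ lies in the image under $\Phi$ of $P_0\cap B_{1+C\delta}(0)$. Now use parts B) and C) of Theorem \ref{thm:main}.
\end{proof}

\section{Metric spaces}

We prove Theorem \ref{thm:metric} by embedding $X$ in Hilbert space with flat image. David and Toro \cite{DT1} constructed embeddings of this kind with constants depending on $k$, following Assouad \cite{A}. To keep the loss logarithmic, we first build charts that are accurate far below their own scale.

We use repeatedly the following consequence of the definition: if $d(x,x')+r\le R$, then a $\delta$-chart on $B_R(x')$ restricts to a $(C\delta R/r)$-chart on $B_r(x)$.

\subsection{Almost closed forms}
The dyadic argument in the next lemma is modeled on the logarithmic estimates for twisted Hilbert spaces in \cite{ELP,Kal}.

\begin{lemma}\label{lem:closed}
Let $Y$ be a finite metric space in which the ratio of any two nonzero distances is at most $2^m$, where $m\ge1$ is an integer. Let $0<\eps\le1/m$, and let $\omega$ be a form on $Y$ with $d/2\le|\omega|\le2d$ and
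\[
|\omega(x,y)+\omega(y,z)-\omega(x,z)|\le\eps\,(d(x,y)+d(y,z)).
\]
Then there is $g:Y\to K$ with $|g(y)-g(x)-\omega(x,y)|\le C\eps m\,d(x,y)$ for all $x,y$.
\end{lemma}

\begin{proof}
Scale so that $Y$ has diameter $1$. By Lemma \ref{lem:dual}, we may fix positive symmetric weights $\lambda_{xy}$ on pairs of distinct points. Consider the chain with $p(x,x)=1/2$ in which, for $x\ne y$, the probability that $(Z_0,Z_1)=(x,y)$ is proportional to $\lambda_{xy}/d(x,y)^2$. Put $s^2=\E\,d(Z_0,Z_1)^2\ge4^{-m}/2$. We must find $g$ with
\begin{equation}\label{eq:closed-goal}
\E|g(Z_1)-g(Z_0)-\omega(Z_0,Z_1)|^2\le C\eps^2m^2s^2.
\end{equation}
Define $u_i$ by $\|d(Z_0,Z_{2^i})\|_{L^2}=2^{i/2}s\,u_i$. For $n=2^l$ and $i\le l$, let $I_i$ be the sum of $\omega$ along the path $Z_0,Z_{2^i},Z_{2\cdot2^i},\dots,Z_n$.

The difference $I_i-I_{i+1}$ is a sum of $n/2^{i+1}$ terms of the form $\omega(x,y)+\omega(y,z)-\omega(x,z)$, one for each block of length $2^{i+1}$. Each term changes sign when its block is reversed. So \eqref{eq:sqrt} gives $\|I_i-I_{i+1}\|_{L^2}\le4\eps\sqrt n\,s\,u_i$, and therefore
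\begin{equation}\label{eq:dyadic}
\|I_0-\omega(Z_0,Z_n)\|_{L^2}\le4\eps\sqrt n\,s\sum_{i<l}u_i.
\end{equation}
Also $\|I_0\|_{L^2}\le4\sqrt n\,s$ by \eqref{eq:sqrt}. Since $d\le2|\omega|$, we get $u_l\le8+8\eps\sum_{i<l}u_i$. Hence $u_l\le8(1+8\eps)^l\le C$ for $l\le2m$. For larger $l$ we use $u_l\le2^{-l/2}/s\le2^{m+1-l/2}$. Thus $\sum_iu_i\le Cm$.

As $|\omega|\le2$, \eqref{eq:dyadic} now gives $\|I_0\|_{L^2}\le C\eps m\sqrt n\,s$ for large $n$. Lemma \ref{lem:potential} with $f=0$ yields \eqref{eq:closed-goal}.
\end{proof}

\subsection{Comparing charts}
Logarithmic bounds for approximating near-isometries by isometries are due to Kalton \cite{Kal} and Vestfrid \cite{V}. We include a proof of the version that we need.

\begin{lemma}\label{lem:linear}
Let $\phi,\phi'$ be $\eps$-charts on $B_r(x)$ that vanish at $x$, with $0<\eps\log(2k)\le c$. Then $|\phi'-O\phi|\le C\eps\log(2k)\,r$ for some orthogonal map $O$.
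\end{lemma}

\begin{proof}
Take $r=1$. By polarization, $\langle\phi y,\phi y'\rangle$ and $\langle\phi'y,\phi'y'\rangle$ differ by at most $C\eps$. For each unit vector $u$, choose $y(u)$ with $|\phi(y(u))-u|\le2\eps$. For $t\ge0$ put
\[
T(tu)=\tfrac t2\big(\phi'(y(u))-\phi'(y(-u))\big).
\]
Then $T$ is odd and homogeneous, and $|\langle Tv,\phi'y\rangle-\langle v,\phi y\rangle|\le C\eps|v|$ for all $v$ and $y$. The images of both charts are $\eps$-dense in the unit ball, so testing against them gives
\begin{equation}\label{eq:quasi}
|T(u+v)-Tu-Tv|\le C\eps(|u|+|v|),\quad\big||Tv|-|v|\big|\le C\eps|v|,\quad|T\circ\phi-\phi'|\le C\eps.
\end{equation}
Let $N=10k^2$. Apply Lemma \ref{lem:closed} to $\omega(u,v)=T(v-u)$ on $\mathbb Z^k\cap[-2N,2N]^k$. We get $g$ with
\[
|g(v)-g(u)-T(v-u)|\le\eta|v-u|,\qquad\eta=C\eps\log(2k).
\]
Let $L$ be the linear map that sends the basis vector $e_i$ to the average of $g(u+e_i)-g(u)$ over $u\in Y'=\mathbb Z^k\cap[-N,N]^k$. This difference oscillates by at most $2\eta$. So translating $Y'$ by a lattice vector of $\ell^1$ norm at most $2k$ changes its average by at most $2\eta k/N$.

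Let $v\in\mathbb Z^k$ have $\ell^1$ norm at most $2k$. Write $g(u+v)-g(u)$ as a sum of at most $2k$ unit steps and average over $Y'$. This gives $|Lv-Tv|\le\eta(|v|+1)$.

Every vector of length $\sqrt k$ is within $\sqrt k/2$ of such a $v$. So by \eqref{eq:quasi}, the finite number $M=\sup_{|u|=1}|Lu-Tu|$ satisfies $M\le C\eta+M/2$. Hence $M\le C\eta$, and the singular values of $L$ are within $C\eta$ of $1$. Take $O$ from the polar decomposition of $L$.
\end{proof}

\subsection{Accurate charts}

\begin{lemma}\label{lem:charts}
Let $m\ge2$ be an integer with $\eta:=\delta m^2\log(2k)\le c$. Suppose that all balls $B_r(x)$ with $x\in B_R(x_0)$ and $r\le200R$ have $\delta$-charts. Then there is a $2\sqrt k$-Lipschitz map $\psi:X\to\R^k$ with the following property. If $z\in B_{R/2}(x_0)$, $2^{-m}R\le s\le R/4$, and $\phi$ is a $\delta$-chart on $B_s(z)$ vanishing at $z$, then for some orthogonal $O$,
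\[
|\psi-\psi(z)-O\phi|\le C\big(\eta s+2^{-m}\sqrt k\,R\big)\qquad\text{on }B_s(z).
\]
\end{lemma}

\begin{proof}
Take $R=1$, $t_j=10^{2-j}$ and $\delta'=\delta\log(2k)$. For $x\in B_1(x_0)$ we choose charts $\phi_{j,x}$ on $B_{t_j}(x)$ that vanish at $x$. The $\phi_{0,x}$ are restrictions and translates of one fixed $\delta$-chart on $B_{200}(x_0)$. For $j\ge1$, we use Lemma \ref{lem:linear} to rotate a $\delta$-chart so that
\begin{equation}\label{eq:align}
|\phi_{j,x}-\phi_{j-1,x}|\le C\delta't_j\qquad\text{on }B_{t_j}(x).
\end{equation}
Suppose that $x,z\in B_1(x_0)$ and $d(x,z)\le t_i/2$. For $j\le i$, Lemma \ref{lem:linear} gives orthogonal maps $O_j$, with $O_0=\id$, such that
\[
|\phi_{j,z}-\phi_{j,z}(x)-O_j\phi_{j,x}|\le C\delta't_j\qquad\text{on }B_{t_j/2}(x).
\]
Comparing consecutive indices by \eqref{eq:align}, we get $\|O_j-O_{j-1}\|\le C\delta'$. Hence
\begin{equation}\label{eq:holonomy}
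|\phi_{i,z}-\phi_{i,z}(x)-\phi_{i,x}|\le C(i+1)\delta't_i\qquad\text{on }B_{t_i/2}(x).
\end{equation}

Let $Y$ be a maximal $2^{-m}$-separated subset of $B_1(x_0)$. It is finite, since the charts show that this ball is totally bounded. For distinct $x,y\in Y$, let $j$ be the largest index with $d(x,y)\le t_j/10$, and put
\[
\omega(x,y)=\tfrac12\big(\phi_{j,x}(y)-\phi_{j,y}(x)\big).
\]
If $z\in B_1(x_0)$, $t_i\ge2^{-m}$ and $x,y\in Y\cap B_{t_i/20}(z)$, then $j\ge i$. Summing \eqref{eq:align} from $i+1$ to $j$ and using \eqref{eq:holonomy}, we find
\begin{equation}\label{eq:omega}
|\omega(x,y)-\phi_{i,z}(y)+\phi_{i,z}(x)|\le Cm\delta't_i.
\end{equation}
For any pair or triple in $Y$, we can apply this with $z$ one of its points and $t_i$ comparable to its diameter. So $\omega$ satisfies the hypotheses of Lemma \ref{lem:closed} with $\eps=Cm\delta'$. We obtain $g:Y\to\R^k$ with $|g(y)-g(x)-\omega(x,y)|\le C\eta\,d(x,y)$. In particular $g$ is $2$-Lipschitz. Extend each coordinate to $X$ with the same Lipschitz constant, and call the result $\psi$.

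Given $z$, $s$ and $y\in B_s(z)$, choose points of $Y$ within $2^{-m}$ of $y$ and $z$. Apply \eqref{eq:omega} to them, with the largest $i$ such that $t_i\ge40s$. This gives
\[
|\psi(y)-\psi(z)-\phi_{i,z}(y)|\le C\big(\eta s+2^{-m}\sqrt k\big).
\]
Finally compare $\phi_{i,z}$ with $\phi$ on $B_s(z)$ by Lemma \ref{lem:linear}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:metric}}

Fix a small $\eps>0$, depending only on $\gamma$. Put
\[
\kappa=\eps^2,\qquad N=\lceil\kappa^{-1}\log(k/\eps)\rceil,\qquad R_j=e^{-j},\qquad\rho_j=\eps R_j/k.
\]
Let $m$ be the least integer with $2^{-m}\le10^{-3}e^{-N}\eps^2k^{-3/2}$. Then $m\le C(\eps)\log(2k)$. So we can choose $c(\gamma)$ to ensure that $\delta m^2\log(2k)\le c\eps$. Let $D=\{x:d(x,p)\le20\}$.

\subsubsection{One scale}
Let $F_0$ be the map of Lemma \ref{lem:charts} for $x_0=p$ and $R=400$.

For $j\ge1$, let $\{x_i\}$ be a maximal $R_j/4$-separated subset of $D$, and let $\psi_i$ be the map of Lemma \ref{lem:charts} for $x_0=x_i$ and $R=4R_j$. We need a partition of unity whose Lipschitz constant is only polynomial in $k$, as in \cite{LN}. Put
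\[
\tau_i(x)=(1-d(x,x_i)/R_j)_+,\qquad\tau(x)=(\tau_i(x)^k)_i\in\ell^2,\qquad\varphi=\tau/|\tau|.
\]
For $x\in D$, a volume comparison in a chart on $B_{R_j}(x)$ shows that at most $12^k$ of the $\tau_i(x)$ are nonzero. One of them is at least $3/4$. By H\"older's inequality,
\[
\sum_{\tau_i>0}\tau_i^{2k-2}\le12\,|\tau|^{2-2/k}\le C|\tau|^2.
\]
Hence $|\tau(x)-\tau(y)|\le Ck\max\{|\tau(x)|,|\tau(y)|\}\,d(x,y)/R_j$, and $\varphi$ is $Ck/R_j$-Lipschitz on $D$. With $W$ as in \eqref{eq:W}, define
\[
F_j(x)=\rho_j\big(\varphi_i(x)\,W(\psi_i(x)/\rho_j)\big)_i.
\]
Then $|F_j|=\rho_j$ for $j\ge1$, and every $F_j$, including $F_0$, is $C\sqrt k$-Lipschitz.

Let $x\in D$, and let $\phi$ be a $\delta$-chart on $B_s(x)$ that vanishes at $x$. If $j\ge1$ and $e^{-N}\rho_j\le s\le\rho_j$, there is a linear isometry $I_j$, defined on $\R^k$, such that
\begin{equation}\label{eq:onescale}
|F_j-F_j(x)-I_j\phi|\le C(\eps+s/\rho_j)s\qquad\text{on }D\cap B_s(x).
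\end{equation}
To see this, note that freezing $\varphi$ at $x$ costs $Ck\rho_js/R_j=C\eps s$. For each $i$ with $\varphi_i(x)\ne0$, Lemma \ref{lem:charts} and the choice of $m$ give $|\psi_i-\psi_i(x)-O_i\phi|\le C\eps s$. Now use \eqref{eq:W}, and take
\[
I_j=\big(\varphi_i(x)\,DW(\psi_i(x)/\rho_j)\,O_i\big)_i.
\]
For $j=0$ and $e^{-N}\rho_0\le s\le100$, Lemma \ref{lem:charts} gives \eqref{eq:onescale} directly, with right side $C\eps s$.

\subsubsection{All scales}
Put $a_0=1$ and $a_j=e^{2\kappa j}-e^{2\kappa(j-1)}\le2\kappa e^{2\kappa j}$ for $j\ge1$. Define a map from $D$ into a Hilbert space by
\[
F=\bigoplus_{j\ge0}\sqrt{a_j}\,F_j.
\]
Let $x$ and $\phi$ be as above, with $s\le100$. Let $n$ be the largest $j\ge1$ with $\rho_j\ge s$, or $n=0$ if there is none, and put $\lambda=e^{\kappa n}$. Take $I_j$ from \eqref{eq:onescale} for $n-N<j\le n$, and let $I_j$ be any linear isometry for $j\le n-N$. Since $\sum_{j\le n}a_j=\lambda^2$, the map $I=\lambda^{-1}\bigoplus_{j\le n}\sqrt{a_j}I_j$ is a linear isometry. We claim that
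\begin{equation}\label{eq:allscales}
|F-F(x)-\lambda I\phi|\le C\eps\lambda s\qquad\text{on }D\cap B_s(x).
\end{equation}
We split the square of the left side into three parts.
\begin{itemize}
\item The indices $j>n$ contribute at most $4\sum_{j>n}a_j\rho_j^2\le C\kappa\lambda^2s^2$.
\item The indices $n-N<j\le n$ contribute at most $C(\eps^2+\kappa)\lambda^2s^2$. This follows from \eqref{eq:onescale}, since $s/\rho_j\le e^{j-n}$ for $j\ge1$.
\item The indices $j\le n-N$ contribute at most $Cke^{-2\kappa N}\lambda^2s^2\le C\eps^2\lambda^2s^2$, by the Lipschitz bound.
\end{itemize}
This proves \eqref{eq:allscales}.

\subsubsection{Finishing the proof}
Let $h(s)=s\max\{1,\rho_0/s\}^\kappa$. This is increasing, and $\lambda s=(1+O(\kappa))h(s)$. Taking $s=2d(x,y)$ in \eqref{eq:allscales} gives
\begin{equation}\label{eq:snow}
|F(x)-F(y)|=(1+O(\eps))\,h(d(x,y))\qquad\text{for }x,y\in D.
\end{equation}
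So $F$ is $(1+C\eps,1-\kappa)$-bi-H\"older. As $D$ is complete, $S=F(D)$ is closed. Translate so that $F(p)=0$.

Let $F(x)\in B_2(0)$ and $0<r\le2$, and choose $s$ with $h(s)=2r$. By \eqref{eq:snow}, $B_s(x)\subset D$ and $S\cap B_r(F(x))\subset F(B_s(x))$. By \eqref{eq:allscales}, the plane $F(x)+I(\R^k)$ approximates $S$ in $B_r(F(x))$, in both directions, to within $C\eps r$. Thus $S$ is $(k,C\eps)$-flat.

For small $\eps$, Theorem \ref{thm:main} provides a $k$-plane $P_0$ and a homeomorphism $\Phi$. The set $F(B_{1/2}(p))$ is a relatively open subset of $S\cap B_1(0)$. So $\Phi^{-1}\circ F$ maps $B_{1/2}(p)$ onto an open subset of $P_0$. It is $(1+C\eps,1-C\eps^2)$-bi-H\"older, and hence $(2,\gamma)$-bi-H\"older once $\eps$ is small enough. \qed

\end{document}
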